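\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}{Example}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Amax}{\mathcal A_{\max}}
\newcommand{\Ames}{\mathcal A_{\rm mes}}
\newcommand{\Amin}{\mathcal A_{\min}}

\begin{document}
\title[Approximation by finite $p$-groups]
{Approximation of representations and actions of free groups
by finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime. We prove that the representations factoring through
finite $p$-groups are dense in the unitary dual of a free group of finite
rank, and that the action of the group on its pro-$p$ completion weakly
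contains every probability measure preserving action. The same holds for
orientable surface groups, and virtually for hyperbolic $3$-manifold
groups. The full C$^*$-norm on a free group is the limit of the norms in
the free solvable groups, with an error that decays exponentially in the
derived length and in general no faster. As an application we construct a
self-similar free group on the binary tree whose Koopman representation
generates its full group C$^*$-algebra. The proofs use matrix valued
functions on towers of cyclic coverings.
\end{abstract}
\maketitle

\section{Introduction}

A discrete group $\Gamma$ has property FD if the representations factoring
through finite groups are dense in its unitary dual, that is, if they
separate the points of the full group C$^*$-algebra $C^*(\Gamma)$. Choi
\cite{Ch} showed that the finite dimensional representations of a free
group $F$ separate the points of $C^*(F)$, and Lubotzky and Shalom
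\cite{LS} established property FD for free groups and surface groups.
Kechris \cite{Ke} proved a stronger statement about actions: every
probability measure preserving action of $F$ is weakly contained in the
action on the profinite completion. A closely related theorem is due to
Bowen \cite{Bo}. Bowen and Tucker-Drob \cite{BT} treated actions of
surface groups. For recent work on property FD see Fournier-Facio and
Willett \cite{FW}.

These theorems use all finite quotients of $F$, whereas the finite
$p$-groups, for any one prime $p$, already separate the elements of $F$.
This leaves the problem whether $p$-groups also suffice for $C^*(F)$ and
for actions. We know of no earlier answer, even with solvable groups in
place of $p$-groups. Several neighbouring results are negative. By
Jordan's theorem, finite groups cannot approximate a general pair of
unitary matrices in a fixed dimension. Nikolov, Schneider and Thom
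\cite{NST} showed that no non-trivial finitely generated perfect group is
approximable by finite solvable groups with bi-invariant metrics.
Ab\'ert and Elek \cite{AE} showed that a strongly ergodic action of a
finitely generated group weakly contains a finite action only when it has
that action as a factor. So an expanding tower of $p$-groups cannot even
approximate the action of $F$ on a quotient isomorphic to $A_5$.

In this paper we solve the problem affirmatively, for every prime, for
both representations and actions. We do the same for closed orientable
surface groups and, up to finite index, for free-by-cyclic groups and
hyperbolic $3$-manifold groups. In particular the actions of $F$ on its
pro-$p$, pro-$q$ and profinite completions are all weakly equivalent. For
free groups we bound the error in the norm explicitly. It decays
exponentially in the derived length of the $p$-group, and an example shows
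that faster decay is impossible. We also find a dense locally finite
$p$-subgroup in the unitary group of $\ell^2$.

Our approach is to represent a homomorphism $\theta:F\to K$ by a
$K$-valued function on a finite Schreier graph. The failure of
equivariance is a $K$-valued function on the edges. On a suitable cyclic
covering of the graph, the part of this defect that lies along one cyclic
subgroup of $K$ can be removed almost entirely, and the rest is only
conjugated. When $K$ is finite or is a unitary group, one cyclic subgroup
accounts for a fixed proportion of the defect. A tower of cyclic coverings
therefore makes the defect as small as we wish, although $K$ need not be
solvable.

The restriction to $p$-groups matters for actions on rooted trees, since
every finite level of the binary tree is acted on through a $2$-group.
Grigorchuk and Nekrashevych \cite{GN} associated to a self-similar group
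three C$^*$-algebras and surjections $\Amax\to\Ames\to\Amin$, and asked
when these maps are isomorphisms \cite[Problems 1 and 2]{GN}. For a
countable level-transitive group, the second map is an isomorphism exactly
when the action on a generic boundary orbit is amenable; see Grigorchuk
\cite{Gr} and Hu and Yang \cite{HY}. We show that amenability does not
govern the first map. There is a level-transitive self-similar free group
$G$ on the binary tree with $\Amax=\Ames=C^*(G)$ and $\Amin=C^*_r(G)$.
This group has infinite rank, and we do not obtain a general criterion for
the first map.

The paper is organized as follows. Section 2 recalls weak containment and
constructs the self-similar group. Section 3 carries out the reduction of
the defect on cyclic coverings. In Section 4 we treat free groups, pass to
extensions by $\Z$, and deduce the main theorem (Theorem \ref{thm:main})
and its corollaries.

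\section{Pro-$p$ completions and actions on rooted trees}

We fix a prime $p$. Let $\Gamma$ be a countable group. A
\emph{$p$-quotient} of $\Gamma$ is a quotient that is a finite $p$-group.
A \emph{$p$-set} is a non-empty finite $\Gamma$-set on which $\Gamma$ acts
through a $p$-quotient. Finite sets always carry the uniform probability
measure. If $\Gamma$ is finitely generated, $\widehat\Gamma_p$ denotes the
inverse limit of its $p$-quotients, with Haar measure and the action of
$\Gamma$ by left translation.

For $x\in\C\Gamma$, let $\|x\|$ be its norm in $C^*(\Gamma)$ and $\|x\|_1$
its $\ell^1$-norm. If $Q$ is an amenable quotient of $\Gamma$, we write
$\|x\|_Q$ for the norm of $x$ on $\ell^2(Q)$. By amenability this is the
largest norm of $x$ in a unitary representation of $Q$.

By an \emph{action} on a probability space we mean a measure preserving
action on a standard probability space, possibly with atoms. A
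\emph{labelling} of an action on $(X,\mu)$ is a measurable map $\alpha$
from $X$ to a finite set $A$. For a finite set $T\subset\Gamma$ we put
\[
 \alpha^T:X\to A^T,\qquad \alpha^T(x)=(\alpha(\gamma x))_{\gamma\in T}.
\]
Laws of random variables are compared in total variation distance. We use
the weak containment of Kechris in the following standard form; see
\cite{AW}.

\begin{defn}
An action on $X$ is \emph{weakly contained} in an action on $Y$, written
$X\prec Y$, if for every labelling $\alpha:X\to A$, every finite
$T\subset\Gamma$ and every $\varepsilon>0$ there is a labelling
$\beta:Y\to A$ such that the laws of $\alpha^T$ and $\beta^T$ are within
$\varepsilon$ of each other. A finitely generated group $\Gamma$ is
\emph{$p$-universal} if $X\prec\widehat\Gamma_p$ for every action of
$\Gamma$ on a probability space $X$.
\end{defn}

Weak containment is transitive, and every factor of $Y$ is weakly
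contained in $Y$.

\begin{lemma}\label{lem:weak}
Let $\Gamma$ act on a probability space $Y$.
\begin{enumerate}
\item Let $\Omega$ be a finite $\Gamma$-set. Suppose that for every finite
$T\subset\Gamma$ and $\varepsilon>0$ there is a measurable map
$f:Y\to\Omega$ whose law is within $\varepsilon$ of the uniform measure,
and such that $f(\gamma y)=\gamma f(y)$ for all $\gamma\in T$ and all $y$
outside a set of measure at most $\varepsilon$. Then $\Omega\prec Y$.
\item If $X$ is an inverse limit of finite $\Gamma$-sets, each weakly
contained in $Y$, then $X\prec Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a labelling $\alpha$ of $\Omega$, the laws of $\alpha^T$ and
$(\alpha\circ f)^T$ are within $2\varepsilon$.

(2) A labelling $\alpha$ of $X$ agrees, outside a set of measure
$\varepsilon$, with a labelling that factors through one of the finite
sets. This replacement changes the law of $\alpha^T$ by at most
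$|T|\varepsilon$.
\end{proof}

The passage from actions to representations is well known.

\begin{lemma}\label{lem:koopman}
If $\Gamma$ is $p$-universal, then $\|x\|=\sup_Q\|x\|_Q$ for every
$x\in\C\Gamma$, where $Q$ ranges over the $p$-quotients of $\Gamma$.
\end{lemma}

\begin{proof}
Let $\kappa_X$ be the Koopman representation on $L^2(X)$. For a simple
function $\xi=h\circ\alpha$, the numbers $\|\xi\|$ and
$\|\kappa_X(x)\xi\|$ are continuous functions of the law of $\alpha^T$,
where $T$ consists of $1$ and the inverses of the elements in the support
of $x$. Hence $X\prec Y$ implies $\|\kappa_X(x)\|\le\|\kappa_Y(x)\|$. By
the Gaussian construction, every unitary representation on a separable
Hilbert space is contained in some $\kappa_X$ \cite[Appendix E]{Ke2}.
Finally, the invariant subspaces $\ell^2(Q)$ form a directed family with
dense union in $L^2(\widehat\Gamma_p)$.
\end{proof}

We shall use the following theorem for actions. Our estimates for
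representations of free groups do not depend on it.

\begin{thm}[Kechris \cite{Ke}; see also Bowen \cite{Bo}]\label{thm:kechris}
Every action of a free group of finite rank on a probability space is
weakly contained in the translation action on its profinite completion.
\end{thm}

\begin{exam}[congruence quotients]
Let $F\subset SL_2(\Z)$ be the free subgroup of finite index generated by
$a=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$b=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
Its images modulo $2^k$ are $2$-groups, and they separate the elements of
$F$. By Selberg's theorem, the spectra of $a+a^{-1}+b+b^{-1}$ in these
quotients all miss some interval $(4-\delta,4)$. The spectrum in $C^*(F)$
is $[-4,4]$, as the characters of $F$ show. Thus a family of
$2$-quotients can separate $F$ without separating $C^*(F)$.
\end{exam}

We turn to trees. Let $\Sigma=\Z/p\Z$, and regard the set $\Sigma^*$ of
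finite words as the $p$-ary rooted tree. The \emph{section} $g|_v$ of an
automorphism $g$ at $v\in\Sigma^*$ is defined by $g(vu)=g(v)\,g|_v(u)$.
We have $(gh)|_v=g|_{h(v)}h|_v$. A group of automorphisms is
\emph{self-similar} if it contains all sections of its elements, and
\emph{level-transitive} if it is transitive on each $\Sigma^n$.

Let $G$ be countable, self-similar and level-transitive. The three
algebras of \cite{GN} are as follows. The algebra $\Amax$ is generated by
$G$ inside the universal C$^*$-algebra of a unitary representation of $G$
and Cuntz isometries $(V_x)_{x\in\Sigma}$ with $gV_x=V_{g(x)}g|_x$. The
algebra $\Ames$ is generated by the Koopman representation on the boundary
$\Sigma^{\mathbb N}$ with the uniform product measure. The algebra $\Amin$
is generated by the permutation representation on the orbit of a generic
boundary point. Here a point is \emph{generic} if each element of $G$
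fixing it fixes a neighbourhood of it pointwise. The identity of $G$
induces surjections
\begin{equation}\label{eq:chain}
 C^*(G)\longrightarrow\Amax\longrightarrow\Ames\longrightarrow\Amin .
\end{equation}

\begin{lemma}\label{lem:tree}
Let $G$ be the free group with basis $\{b_w\mid w\in\Sigma^*\}$, and put
$G_D=\langle b_w\mid |w|\le D\rangle$. There is a faithful,
level-transitive, self-similar action of $G$ on $\Sigma^*$ such that:
\begin{enumerate}
\item for every $D\ge1$ and every $p$-quotient $Q$ of $G_D$, some
non-empty $G_D$-invariant subset of some level maps equivariantly onto
$Q$;
\item every section of a non-trivial element is non-trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Any function $e:\Sigma^*\to\Sigma$ defines an action by
\[
 b_w(x_1x_2\cdots x_n)=x_1'x_2'\cdots x_n',\qquad
 x_i'=x_i+e(wx_1\cdots x_{i-1}).
\]
For this action $b_w|_v=b_{wv}$. We list the countably many pairs $(D,Q)$
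in (1) with $Q$ non-trivial, and define $e$ in stages, one for each pair.

Suppose that $e$ is defined exactly on the words of length less than $n$,
and that the next pair is $(D,Q)$, with $|Q|=p^M$. The permutations of
$\Sigma^M$ of the form $x_i\mapsto x_i+e'(x_1\cdots x_{i-1})$ constitute a
Sylow $p$-subgroup of the symmetric group. By Sylow's theorem we can
identify the $G_D$-set $Q$ with $\Sigma^M$ in such a way that each $b_w$,
$|w|\le D$, acts as a permutation $\tau_w$ of this form. Let $e_w$ be the
corresponding function on the words of length less than $M$. Put
$y=10^D$, a word of length $D+1$, and define
\begin{equation}\label{eq:e}
 e(wvyu)=e_w(u)\qquad(|w|\le D,\ |v|=n,\ |u|<M).
\end{equation}
On all other words of length between $n$ and $n+2D+M$, put $e=0$.

In a word $wvyu$ as in \eqref{eq:e}, the letter in position $|w|+n+1$ is
$1$ and the next $D$ letters are $0$. So a word has at most one such
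decomposition, and \eqref{eq:e} is consistent. We also have $e(wvy')=0$
whenever $|w|\le D$, $|v|=n$ and $y'$ is a proper prefix of $y$. Indeed,
suppose that $wvy'=\tilde w\tilde vyu$ is a decomposition as in
\eqref{eq:e}. Comparing lengths gives
\[
 D\ge|w|-|\tilde w|\ge D+1-|y'|\ge1 .
\]
Hence $y'$ is not empty, and the letter in position $|w|+n+1$ is $1$ on
the left and $0$ on the right, which is impossible. Consequently
\[
 b_w(vyu)=b_w(v)\,y\,\tau_w(u)
 \qquad(|w|\le D,\ v\in\Sigma^n,\ u\in\Sigma^M).
\]
The set $\Sigma^ny\Sigma^M$ is therefore invariant under $G_D$ and maps
equivariantly onto $Q$. This proves (1).

Free groups are residually finite $p$-groups, so (1) shows that the action
is faithful. The elements $b_{wvy}$ act on $\Sigma^M$ as the $\tau_w$, so
$G$ is transitive on $\Sigma^M$. Every $M\ge1$ occurs, since $\Z/p^M\Z$ is
a quotient of $G_1$.

The section at $v$ of a reduced word
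$b_{w_1}^{\pm1}\cdots b_{w_k}^{\pm1}$ has the form
$b_{w_1v_1}^{\pm1}\cdots b_{w_kv_k}^{\pm1}$, with the same signs and with
$|v_i|=|v|$ for all $i$. Since $w_iv_i=w_{i+1}v_{i+1}$ forces
$w_i=w_{i+1}$, this word is again reduced. This proves (2).
\end{proof}

\section{Matrix valued functions on cyclic coverings}

In this section $\Gamma=P*F$, where $P$ is a finite $p$-group and $F$ is
free on a finite set $S$. The group $P$ will be trivial in every
application except Corollary \ref{cor:dense}. Let $\theta:\Gamma\to K$ be
a homomorphism into a group $K$. Let $\ell:K\to[0,\infty)$ be a bounded
function that is invariant under conjugation.

\begin{defn}
A \emph{frame} on a $p$-set $\Omega$ is a map $f:\Omega\to K$ with
$f(gz)=\theta(g)f(z)$ for all $g\in P$ and $z\in\Omega$. Its
\emph{defect} and its \emph{energy} are
\[
 c(s,z)=f(sz)^{-1}\theta(s)f(z),\qquad
 E(f)=\frac1{|\Omega|}\sum_{z\in\Omega}\sum_{s\in S}\ell(c(s,z)).
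\]
The \emph{length} of $\Omega$ is the derived length of the image of
$\Gamma$ in the symmetric group of $\Omega$.
\end{defn}

Our starting point is $\Omega_0=P$, on which $P$ acts by left translation
and $F$ acts trivially, with the frame $f_0=\theta|_P$. Its energy is at
most $|S|\sup\ell$. If $P$ is trivial, then $\Omega_0$ is a point and has
length $0$.

\begin{lemma}\label{lem:lift}
Let $f$ be a frame on a $p$-set $\Omega$, with defect $c$. Let $k\in K$,
let $n:S\times\Omega\to\Z$ be any function, and let $\delta>0$. Then there
are a $p$-set $\Omega'$ and a frame $f'$ on it such that
\[
 E(f')\le\delta+\frac1{|\Omega|}\sum_{z\in\Omega}\sum_{s\in S}
 \ell\bigl(k^{-n(s,z)}c(s,z)\bigr).
\]
Moreover $\Omega'$ maps equivariantly onto $\Omega$, and its length
exceeds that of $\Omega$ by at most one.
\end{lemma}

\begin{proof}
Let $q$ be a power of $p$ and put $\Omega'=\Omega\times\Z/q\Z$. Since
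$\Gamma=P*F$ and $F$ is free, the formulas
\[
 g(z,i)=(gz,i)\quad(g\in P),\qquad
 s(z,i)=(sz,\,i+n(s,z))\quad(s\in S)
\]
define an action. If $Q$ is the image of $\Gamma$ on $\Omega$, then its
image on $\Omega'$ lies in $(\Z/q\Z)^\Omega\rtimes Q$. So $\Omega'$ is a
$p$-set, and the last assertion holds.

Represent the residues by $0\le i<q$ and put $f'(z,i)=f(z)k^i$. This is a
frame. Fix $(s,z)$ and write $n=n(s,z)$. If $0\le i+n<q$, then the defect
of $f'$ at $(s,(z,i))$ is
\[
 k^{-i-n}f(sz)^{-1}\theta(s)f(z)k^i
 =k^{-i}\bigl(k^{-n}c(s,z)\bigr)k^i ,
\]
a conjugate of $k^{-n}c(s,z)$. There are at most $|n|$ other values of
$i$. In total they contribute at most $|S|(\sup\ell)(\max|n|)/q$ to the
energy, and this is less than $\delta$ for large $q$.
\end{proof}

We apply the lemma to finite groups and to unitary groups.

\begin{prop}\label{prop:finite}
Let $K$ be a non-trivial finite group, and let $\ell$ be the indicator
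function of $K\setminus\{1\}$. For every $d\ge0$ there is a frame $f_d$ on
a $p$-set with
\[
 E(f_d)\le|S|\,(1-|K|^{-1})^d .
\]
\end{prop}

\begin{proof}
Let $f$ be a frame with $E(f)>0$. Among the pairs $(s,z)$ with
$c(s,z)\ne1$, a proportion of at least $1/(|K|-1)$ have the same defect
$k$. Put $n(s,z)=1$ on these pairs and $n(s,z)=0$ on all others. Lemma
\ref{lem:lift} gives a frame $f'$ with
\[
 E(f')\le\delta+\Bigl(1-\frac1{|K|-1}\Bigr)E(f).
\]
For small $\delta$ this is at most $(1-|K|^{-1})E(f)$. We iterate, starting
from $f_0$ and stopping if the energy becomes zero.
\end{proof}

On $U(m)$ we use the bi-invariant Riemannian distance defined by the inner
product $\langle X,Y\rangle=\operatorname{Re}\operatorname{Tr}(X^*Y)$ on
the skew-Hermitian matrices. These form a real vector space of dimension
$m^2$, whose norm we denote by $\|\cdot\|_2$. The geodesics through $1$
are the one-parameter subgroups. So each $u\in U(m)$ can be written as
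$e^X$ with $\|X\|_2=\dist(1,u)\le\pi\sqrt m$, and
$\|u-1\|\le\dist(1,u)$. The derivative of the exponential map at $X$ sends
$Y$ to $\int_0^1e^{tX}Ye^{(1-t)X}\,dt$, which has norm at most $\|Y\|_2$.
Therefore
\begin{equation}\label{eq:exp}
 \dist(e^X,e^Y)\le\|X-Y\|_2 .
\end{equation}

\begin{prop}\label{prop:unitary}
Let $K=U(m)$ and $\ell(u)=\dist(1,u)^2$. For every $d\ge0$ there is a
frame $f_d$ on a $p$-set $\Omega_d$ with
\[
 E(f_d)\le\pi^2m\,|S|\Bigl(1-\frac1{2m^2}\Bigr)^d .
\]
The set $\Omega_d$ maps equivariantly onto $\Omega_0$, and its length
exceeds that of $\Omega_0$ by at most $d$.
\end{prop}

\begin{proof}
Let $f$ be a frame on $\Omega$ with $E(f)>0$. Write
$c(s,z)=e^{X(s,z)}$ with $\|X(s,z)\|_2^2=\ell(c(s,z))$. In any orthonormal
basis of the skew-Hermitian matrices there is a vector $Y$ with
\[
 \sum_{s,z}\langle X(s,z),Y\rangle^2\ge
 \frac1{m^2}\sum_{s,z}\|X(s,z)\|_2^2 .
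\]
Given $\eta>0$, put $k=e^{\eta Y}$ and choose integers $n(s,z)$ with
$|\eta\,n(s,z)-\langle X(s,z),Y\rangle|\le\eta$. Omitting the arguments
$(s,z)$ and using \eqref{eq:exp}, we get
\[
 \ell(k^{-n}c)=\dist(e^{n\eta Y},e^X)^2\le\|X-n\eta Y\|_2^2
 \le\|X\|_2^2-\langle X,Y\rangle^2+\eta^2 .
\]
Lemma \ref{lem:lift} gives a frame $f'$ with
$E(f')\le\delta+|S|\eta^2+(1-m^{-2})E(f)$. For small $\eta$ and $\delta$
this is at most $(1-\frac1{2m^2})E(f)$. We iterate as before, starting
from $E(f_0)\le\pi^2m|S|$.
\end{proof}

A unitary frame of small energy gives an approximate embedding of $\theta$
in a multiple of a permutation representation.

\begin{lemma}\label{lem:isometry}
Let $K$ and $\ell$ be as in Proposition \ref{prop:unitary}, and let $f$ be
a frame on $\Omega$. Let $\Gamma$ act on $\ell^2(\Omega,\C^m)$ by
$(\lambda(\gamma)\zeta)(z)=\zeta(\gamma^{-1}z)$. Then there is an isometry
$V:\C^m\to\ell^2(\Omega,\C^m)$ such that
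\[
 V\theta(g)=\lambda(g)V\quad(g\in P),\qquad
 \|V\theta(\gamma)-\lambda(\gamma)V\|\le|\gamma|\sqrt{E(f)}
 \quad(\gamma\in F),
\]
where $|\gamma|$ is the word length.
\end{lemma}

\begin{proof}
Put $(V\xi)(z)=|\Omega|^{-1/2}f(z)^{-1}\xi$. This is an isometry, and it
intertwines the actions of $P$ because $f$ is a frame. For $s\in S$,
\[
 \bigl(V\theta(s)\xi-\lambda(s)V\xi\bigr)(sz)
 =|\Omega|^{-1/2}\bigl(c(s,z)-1\bigr)f(z)^{-1}\xi .
\]
Summing the squared norms over $z$ proves the estimate for $\gamma=s$.
Multiplication by unitaries gives it for $s^{-1}$, and the triangle
inequality gives it for all $\gamma\in F$.
\end{proof}

\section{Approximation of representations and actions}

We begin with the norm estimate for free groups.

\begin{prop}\label{prop:norm}
Let $F$ be free of finite rank $n$. Let $x\in\C F$ be supported in the
ball $B_r$ of radius $r$, and put $m=|B_r|$. For every $d\ge0$ there is a
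$p$-quotient $Q$ of $F$, of derived length at most $d$, such that
\[
 0\le\|x\|-\|x\|_Q\le
 \pi r\sqrt{nm}\;\|x\|_1\Bigl(1-\frac1{2m^2}\Bigr)^{d/2}.
\]
\end{prop}

\begin{proof}
The norm of $x$ is attained in a finite dimensional representation. This
refinement of Choi's argument is due to Fritz, Netzer and Thom \cite{FNT},
and we recall a proof. Choose a unitary representation $\sigma$ and a unit
vector $\xi$ with $\|\sigma(x)\xi\|=\|x\|$. Let $W$ be the span of
$\sigma(B_r)\xi$, so that $\dim W\le m$. For each basis element $s$ of
$F$, extend the isometry $\sigma(s):W\cap\sigma(s)^{-1}W\to W$ to a unitary
$\theta(s)$ of $W$. Induction on the word length gives
$\theta(\gamma)\xi=\sigma(\gamma)\xi$ for $\gamma\in B_r$. Hence
$\|\theta(x)\xi\|=\|x\|$.

Apply Proposition \ref{prop:unitary} and Lemma \ref{lem:isometry} to
$\theta$, with $P$ trivial, and let $Q$ be the image of $F$ on $\Omega_d$.
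It has derived length at most $d$, and
\[
 \|x\|_Q\ge\|\lambda(x)V\xi\|\ge\|x\|-r\|x\|_1\sqrt{E(f_d)} .
\]
The bound for $E(f_d)$ increases with the dimension, so we may replace
$\dim W$ by $m$ in it.
\end{proof}

Exponential decay is the best one can have, even if all solvable quotients
are allowed. We write $F^{(d)}$ for the $d$-th derived subgroup.

\begin{prop}\label{prop:sharp}
Let $F$ be free of finite rank at least two. There are $x\in\C F$ and
$C>0$ such that $\|x\|-\|x\|_{F/F^{(d)}}\ge C\,16^{-d}$ for all $d\ge0$.
\end{prop}

\begin{proof}
Fix a surjection $\theta:F\to A_5$. Let $R$ be a finite set of Schreier
generators of its kernel, so that an element of the kernel of word length
$N$ is a product of at most $N$ elements of $R\cup R^{-1}$. Choose $L\ge1$
such that $\theta(B_L)=A_5$, and choose $g\in B_L$ with $\theta(g)$ of
order two. Put
\[
 \Delta=(1+g)^*(1+g)+\sum_{h\in R}(1-h)^*(1-h),\qquad
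 x=\|\Delta\|_1-\Delta .
\]
Then $0\le x\le\|\Delta\|_1$. In $\ell^2(A_5)$ the operator $\Delta$
vanishes on the $(-1)$-eigenspace of $\theta(g)$, so
$\|x\|=\|\Delta\|_1$.

Every element of $A_5$ is a commutator. By induction on $d$, each one is
the image of an element of $F^{(d)}$ of word length at most $4^dL$. Choose
such an element $w$ with $\theta(w)=\theta(g)$. Then $gw^{-1}$ is a product
of at most $2\cdot4^dL$ elements of $R\cup R^{-1}$.

Let $\sigma$ be a unitary representation of $F/F^{(d)}$, let $\xi$ be a
unit vector, and put $\eta=\langle\sigma(\Delta)\xi,\xi\rangle^{1/2}$. Each
element of $R$ moves $\xi$ by at most $\eta$, and
$\sigma(g)=\sigma(gw^{-1})$. Thus
\[
 2\le\|\xi+\sigma(g)\xi\|+\|\xi-\sigma(g)\xi\|
 \le\eta+2\cdot4^dL\eta\le3\cdot4^dL\eta .
\]
So $\sigma(\Delta)\ge C\,16^{-d}$ with $C=4/(9L^2)$, and the assertion
follows.
\end{proof}

Next we treat actions.

\begin{prop}\label{prop:free}
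Every free group $F$ of finite rank is $p$-universal.
\end{prop}

\begin{proof}
By Theorem \ref{thm:kechris} and Lemma \ref{lem:weak}(2), it suffices to
show that $K\prec\widehat F_p$ for every surjection $\theta:F\to K$ onto a
non-trivial finite group. Let $\varepsilon>0$. Proposition
\ref{prop:finite} gives a frame $f$ on a $p$-set $\Omega$ with
$E(f)\le\varepsilon$. The energy is a weighted average of the energies on
the orbits, so we may take $\Omega$ to be transitive. It is then a factor
of $\widehat F_p$.

For $\gamma\in F$, the equality $f(\gamma z)=\theta(\gamma)f(z)$ fails on a
set of measure at most $|\gamma|\varepsilon$. Let $\nu$ be the law of $f$.
Since $z\mapsto f(\gamma z)$ also has law $\nu$, the measures
$\theta(\gamma)\nu$ and $\nu$ are within $|\gamma|\varepsilon$. Every
element of $K$ is the image of a word of length at most $|K|$. Averaging
over $K$, we see that $\nu$ is within $|K|\varepsilon$ of the uniform
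measure. Lemma \ref{lem:weak}(1), applied to the maps
$\widehat F_p\to\Omega\to K$, completes the proof.
\end{proof}

To reach other groups we use an infinite cyclic quotient. This strategy is
that of Lubotzky and Shalom \cite{LS} and of Bowen and Tucker-Drob
\cite{BT}. We give a direct proof of the version we need, in which all
finite quotients must be $p$-groups.

Call a subgroup $\Lambda\subset\Gamma$ \emph{$p$-embedded} if every normal
subgroup of $p$-power index in $\Lambda$ contains $\Lambda\cap M$ for some
normal subgroup $M$ of $p$-power index in $\Gamma$. As a $\Lambda$-set,
$\Gamma/M$ is a union of copies of $\Lambda/(\Lambda\cap M)$. So if both
groups are finitely generated, Lemma \ref{lem:weak}(2) gives
\begin{equation}\label{eq:embedded}
 \widehat\Lambda_p\prec\widehat\Gamma_p
 \quad\text{as actions of }\Lambda .
\end{equation}

\begin{prop}\label{prop:extension}
Let $\Gamma$ be finitely generated and let $\varphi:\Gamma\to\Z$ be a
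surjective homomorphism. Suppose that every finite subset of $\ker\varphi$
lies in a finitely generated subgroup that is $p$-universal and
$p$-embedded in $\Gamma$. Then $\Gamma$ is $p$-universal.
\end{prop}

\begin{proof}
Fix $t\in\Gamma$ with $\varphi(t)=1$. For a power $q$ of $p$, let $\Gamma$
act on $\Z/q\Z$ through $\varphi$. We first show that
\begin{equation}\label{eq:product}
 \widehat\Gamma_p\times\Z/q\Z\prec\widehat\Gamma_p .
\end{equation}
By Lemma \ref{lem:weak}(2), it is enough to consider $Q\times\Z/q\Z$,
where $Q$ is a $p$-quotient through which $\varphi\bmod q$ factors. The map
$(g,i)\mapsto(g,i-\varphi(g))$ identifies this $\Gamma$-set with
$Q\times I$, where $I=\{0,\dots,q-1\}$ has the trivial action. Let
$L\ge|Q|$ be a power of $p$, and let $Q_L$ be the image of $\Gamma$ in
$Q\times\Z/qL\Z$. It is a $p$-quotient. Define
\[
 f:Q_L\to Q\times I,\qquad f(g,j)=(g,\lfloor j/L\rfloor)
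 \quad(0\le j<qL).
\]
The image of $t^L$ in $Q_L$ is $(1,L)$. Multiplication by it fixes the
first coordinate of $f$ and permutes the values of the second cyclically.
Hence the law of $f$ is uniform. Since $j$ is uniformly distributed,
$f(\gamma y)=\gamma f(y)$ outside a set of measure at most
$|\varphi(\gamma)|/L$. Letting $L$ grow and applying Lemma
\ref{lem:weak}(1), we obtain \eqref{eq:product}.

Now let $\alpha:X\to A$ be a labelling of an action of $\Gamma$, let
$T\subset\Gamma$ be finite, and let $\varepsilon>0$. Put
$r=\max_{\gamma\in T}|\varphi(\gamma)|$ and choose $q$ with
$2r/q<\varepsilon$. For $\gamma\in T$ and $r\le i<q-r$ put
\[
 h(\gamma,i)=t^{-i-\varphi(\gamma)}\gamma t^i\in\ker\varphi .
\]
The set $T'$ of these elements lies in a finitely generated,
$p$-universal, $p$-embedded subgroup $\Lambda$. Consider the labelling
$\alpha'=(\alpha_0,\dots,\alpha_{q-1}):X\to A^q$, where
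$\alpha_i(x)=\alpha(t^ix)$. By \eqref{eq:embedded} we have
$X\prec\widehat\Gamma_p$ as actions of $\Lambda$. So there is a labelling
$\beta'=(\beta_0,\dots,\beta_{q-1})$ of $\widehat\Gamma_p$ such that the
laws of $(\alpha')^{T'}$ and $(\beta')^{T'}$ are within $\varepsilon$.

Label $\widehat\Gamma_p\times\Z/q\Z$ by $\beta(y,i)=\beta_i(t^{-i}y)$, for
$0\le i<q$. If $\gamma\in T$ and $r\le i<q-r$, then
\[
 \alpha(\gamma t^ix)=\alpha_{i+\varphi(\gamma)}(h(\gamma,i)x),\qquad
 \beta\bigl(\gamma(t^iy,i)\bigr)
 =\beta_{i+\varphi(\gamma)}(h(\gamma,i)y).
\]
As $t^i$ preserves the measures, the law of $\beta^T$ conditioned on any
such $i$ is within $\varepsilon$ of the law of $\alpha^T$. The other values
of $i$ have total measure less than $\varepsilon$. Hence the laws of
$\alpha^T$ and $\beta^T$ are within $2\varepsilon$. Together with
\eqref{eq:product}, this proves that $X\prec\widehat\Gamma_p$.
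\end{proof}

\begin{lemma}\label{lem:surface}
The fundamental group $\Gamma$ of a closed orientable surface of positive
genus is $p$-universal.
\end{lemma}

\begin{proof}
Let $\varphi:\Gamma\to\Z$ be the intersection number with a
non-separating simple closed curve. The corresponding infinite cyclic
covering is a chain of copies of the surface cut along that curve. Every
finite subset of $\ker\varphi$ lies in $\Lambda=\pi_1(Y)$, where $Y$ is
the union of some number $j$ of consecutive copies. The group $\Lambda$ is
free of finite rank, so it is $p$-universal by Proposition
\ref{prop:free}. By Proposition \ref{prop:extension}, it remains to show
that $\Lambda$ is $p$-embedded.

Let $q\ge2j$ be a power of $p$. The cyclic covering of degree $q$ is the
union of $Y$ and a connected surface with the same two boundary circles
and of genus at least that of $Y$. Collapsing the surplus handles gives
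the double of $Y$, which folds onto $Y$. Hence $\Lambda$ is a retract of
$\Gamma_q=\varphi^{-1}(q\Z)$, and any homomorphism from $\Lambda$ to a
finite $p$-group extends to $\Gamma_q$. The kernel of the extension has
finitely many conjugates in $\Gamma$, each normal and of $p$-power index in
$\Gamma_q$. Their intersection $M$ is normal and of $p$-power index in
$\Gamma$, and the given homomorphism is trivial on $\Lambda\cap M$.
\end{proof}

\begin{lemma}\label{lem:torus}
Let $N$ be finitely generated and $p$-universal, and let $\psi$ be an
automorphism of $N$ acting trivially on $H_1(N;\Z/p\Z)$. Then
$N\rtimes_\psi\Z$ is $p$-universal.
\end{lemma}

\begin{proof}
Since $N$ is finitely generated, every normal subgroup of $p$-power index
contains a characteristic subgroup $N'$ of $p$-power index. The
automorphism of $N/N'$ induced by $\psi$ is trivial on the Frattini
quotient. By Burnside's theorem its order $q$ is a power of $p$. So
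$(N/N')\rtimes\Z/q\Z$ is a $p$-quotient of $N\rtimes_\psi\Z$ whose kernel
meets $N$ in $N'$. Thus $N$ is $p$-embedded, and Proposition
\ref{prop:extension} applies.
\end{proof}

We can now state and prove our main result.

\begin{thm}\label{thm:main}
Let $p$ be any prime. Let $\Gamma$ be a free group of finite rank or the
fundamental group of a closed orientable surface. Then:
\begin{enumerate}
\item every probability measure preserving action of $\Gamma$ is weakly
contained in the translation action on $\widehat\Gamma_p$;
\item the map $C^*(\Gamma)\to\prod_QC^*(Q)$, where $Q$ ranges over the
$p$-quotients, is injective. Equivalently, the irreducible representations
factoring through finite $p$-groups are dense in the unitary dual of
$\Gamma$.
\end{enumerate}
If $\Gamma$ is a semidirect product $F\rtimes\Z$ with $F$ free of finite
rank, or the fundamental group of a complete hyperbolic $3$-manifold of
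finite volume, then \textup{(1)} and \textup{(2)} hold for a subgroup of
finite index in $\Gamma$, depending on $p$.
\end{thm}

\begin{proof}
Assertion (1) is Proposition \ref{prop:free} and Lemma \ref{lem:surface}.
By Lemma \ref{lem:koopman}, (1) implies that the map in (2) is isometric on
$\C\Gamma$, hence on $C^*(\Gamma)$.

Every complete hyperbolic $3$-manifold of finite volume has a finite
orientable covering that fibres over the circle. This is due to Agol
\cite{Ag} in the closed case and to Wise \cite{Wi} in the cusped case. So
each group in the last assertion has a subgroup of finite index of the form
$N\rtimes_\psi\Z$, where $N$ is a free group of finite rank or a closed
orientable surface group. Some power $\psi^k$ with $k\ge1$ acts trivially
on the finite group $H_1(N;\Z/p\Z)$. Lemma \ref{lem:torus} applies to the
subgroup $N\rtimes_{\psi^k}\Z$.
\end{proof}

\begin{cor}\label{cor:nilpotent}
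Let $F$ be free of finite rank. The actions of $F$ on its profinite
completion and on its pro-$p$ completions, for all primes $p$, weakly
contain one another. For every $x\in\C F$,
\[
 \|x\|=\lim_{k\to\infty}\|x\|_{F/\gamma_k(F)}
      =\lim_{d\to\infty}\|x\|_{F/F^{(d)}},
\]
where $(\gamma_k(F))$ is the lower central series. The second limit is
approached exponentially fast. If the rank is at least two, then for some
$x$ it is approached no faster than exponentially.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm:main}, since
$\widehat F_p$ is a factor of the profinite completion. Both sequences of
norms are non-decreasing and bounded by $\|x\|$. Every $p$-quotient of $F$
is a quotient of some $F/\gamma_k(F)$, and it is a quotient of $F/F^{(d)}$
if its derived length is at most $d$. The rest follows from Propositions
\ref{prop:norm} and \ref{prop:sharp}.
\end{proof}

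\begin{cor}\label{cor:tree}
\begin{enumerate}
\item Every non-trivial free group $F$ of finite rank has a
level-transitive action on the $p$-ary rooted tree, free on the boundary,
whose Koopman representation is faithful on $C^*(F)$.
\item For the self-similar free group $G$ of Lemma \ref{lem:tree},
\[
 \Amax=\Ames=C^*(G),\qquad \Amin=C^*_r(G).
\]
Thus $\Amax\to\Ames$ is an isomorphism and $\Ames\to\Amin$ is not.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The chief factors of a finite $p$-group have order $p$. So there is a
chain $F=N_0\supset N_1\supset\cdots$ of normal subgroups with
$[N_i:N_{i+1}]=p$ that is cofinal among the normal subgroups of $p$-power
index. Its coset tree is the $p$-ary tree, and the boundary is
$\widehat F_p$. The action on the boundary is free because $F$ embeds in
$\widehat F_p$. Now apply Theorem \ref{thm:main}(2).

(2) Let $x\in\C G$, and choose $D\ge1$ with $x\in\C G_D$. Since $G_D$ is a
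retract of $G$, the norms of $x$ in $C^*(G_D)$ and $C^*(G)$ agree. The
Koopman representation contains the permutation representation on each
level. By Lemma \ref{lem:tree}(1), its restriction to $G_D$ contains
$\ell^2(Q)$ for every $p$-quotient $Q$ of $G_D$. By Proposition
\ref{prop:norm}, the norm of $x$ in $\Ames$ is therefore $\|x\|$. So the
first two maps in \eqref{eq:chain} are isomorphisms.

An element fixing a generic point has a trivial section, and is trivial by
Lemma \ref{lem:tree}(2). The representation defining $\Amin$ is thus the
regular representation. It is not faithful on $C^*(G)$, because $G$ is not
amenable.
\end{proof}

The last corollary uses Section 3 with a non-trivial group $P$.

\begin{cor}\label{cor:dense}
Let $H$ be a separable infinite dimensional Hilbert space. The unitary
group $U(H)$ contains an increasing sequence of finite $p$-groups whose
union is dense in the strong operator topology.
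\end{cor}

\begin{proof}
Call a finite subgroup of $U(H)$ \emph{regular} if $H$ is an infinite
multiple of its regular representation. The trivial group is regular, and
$U(H)$ is second countable. So it is enough to prove the following. Given
a regular $p$-group $P$, a unitary $u$, a finite dimensional subspace $W_0$
and $\varepsilon>0$, there is a regular $p$-group containing $P$ and an
element $v$ with $\|(v-u)|_{W_0}\|\le\varepsilon$.

Choose a non-zero finite dimensional $P$-invariant subspace $W$ containing
$W_0+uW_0$, and a unitary $u'$ of $W$ that agrees with $u$ on $W_0$. Define
$\theta:P*\langle s\rangle\to U(W)$ by the given action of $P$ and by
$\theta(s)=u'$. Proposition \ref{prop:unitary} and Lemma
\ref{lem:isometry} give a $p$-set $\Omega$ and a $P$-equivariant isometry
$V:W\to\ell^2(\Omega,W)$ with $\|Vu'-\lambda(s)V\|\le\varepsilon$.

Let $Q$ be the image of $P*\langle s\rangle$ on $\Omega$. The group $P$
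embeds in $Q$, because $\Omega$ maps onto $\Omega_0=P$. Embed the
representation $\ell^2(\Omega,W)$ of $Q$ in $H'=\ell^2(Q)\otimes\ell^2$.
Both $H\ominus W$ and $H'\ominus VW$ contain every irreducible
representation of $P$ with countably infinite multiplicity. So $V$ extends
to a $P$-equivariant unitary $U:H\to H'$. The group $U^*QU$ is regular and
contains $P$, and $v=U^*sU$ has the required property.
\end{proof}

\begin{exam}[the alternating group]
Let $F$ be free of rank two and let $\theta:F\to A_5$ be surjective. No
$2$-set admits an equivariant map to $A_5$, since $A_5$ is not a quotient
of a $2$-group. Nevertheless, by Proposition \ref{prop:finite}, a tower of
$d$ cyclic coverings of $2$-power degree carries a map to $A_5$ that is
equivariant along all but a proportion $(59/60)^d$ of the edges of the
Schreier graph.
\end{exam}

\begin{exam}[homology spheres]
Let $\Gamma$ be the fundamental group of a hyperbolic integral homology
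$3$-sphere. It is perfect, so it has no non-trivial $p$-quotient for any
$p$. The passage to a subgroup of finite index in Theorem \ref{thm:main}
is therefore necessary.
\end{exam}

\begin{thebibliography}{99}

\bibitem{AE} M. Ab\'ert and G. Elek,
\emph{Dynamical properties of profinite actions},
Ergodic Theory Dynam. Systems \textbf{32} (2012), 1805--1835.

\bibitem{AW} M. Ab\'ert and B. Weiss,
\emph{Bernoulli actions are weakly contained in any free action},
Ergodic Theory Dynam. Systems \textbf{33} (2013), 323--333.

\bibitem{Ag} I. Agol,
\emph{The virtual Haken conjecture}, with an appendix by I. Agol,
D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{Bo} L. Bowen,
\emph{Periodicity and circle packings of the hyperbolic plane},
Geom. Dedicata \textbf{102} (2003), 213--236.

\bibitem{BT} L. Bowen and R. Tucker-Drob,
\emph{On a co-induction question of Kechris},
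Israel J. Math. \textbf{194} (2013), 209--224.

\bibitem{Ch} M.-D. Choi,
\emph{The full C$^*$-algebra of the free group on two generators},
Pacific J. Math. \textbf{87} (1980), 41--48.

\bibitem{FW} F. Fournier-Facio and R. Willett,
\emph{The Local Lifting Property, Property FD, and stability of
approximate representations}, arXiv:2603.18456.

\bibitem{FNT} T. Fritz, T. Netzer and A. Thom,
\emph{Can you compute the operator norm?},
Proc. Amer. Math. Soc. \textbf{142} (2014), 4265--4276.

\bibitem{Gr} R. Grigorchuk,
\emph{Some topics in the dynamics of group actions on rooted trees},
Proc. Steklov Inst. Math. \textbf{273} (2011), 64--175.

\bibitem{GN} R. Grigorchuk and V. Nekrashevych,
\emph{Self-similar groups, operator algebras and Schur complement},
J. Mod. Dyn. \textbf{1} (2007), 323--370.

\bibitem{HY} G. Hu and R. Yang,
\emph{Matrix recursions and just-infinite C$^*$-algebras},
arXiv:2612.40202.

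\bibitem{Ke2} A. S. Kechris,
\emph{Global Aspects of Ergodic Group Actions},
Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

\bibitem{Ke} A. S. Kechris,
\emph{Weak containment in the space of actions of a free group},
Israel J. Math. \textbf{189} (2012), 461--507.

\bibitem{LS} A. Lubotzky and Y. Shalom,
\emph{Finite representations in the unitary dual and Ramanujan groups},
in: Discrete Geometric Analysis, Contemp. Math. 347, Amer. Math. Soc.,
2004, 173--189.

\bibitem{NST} N. Nikolov, J. Schneider and A. Thom,
\emph{Some remarks on finitarily approximable groups},
J. \'Ec. polytech. Math. \textbf{5} (2018), 239--258.

\bibitem{Wi} D. T. Wise,
\emph{The Structure of Groups with a Quasiconvex Hierarchy},
Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\end{thebibliography}
\end{document}
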